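# The Gaussian speckle conjecture for the Itô–Schrödinger equation in a fixed medium, including Kolmogorov turbulence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a wave governed by the Itô–Schrödinger equation becomes a circular complex Gaussian field as the propagation distance tends to infinity. The medium is fixed, and no weak-coupling limit is taken. Its spectrum may be non-integrable, as the Kolmogorov spectrum is. The result covers plane waves, spherical waves and narrow beams in every dimension, with a polynomial rate for every moment. In particular, the intensity is asymptotically exponential and the scintillation index tends to 1.

## 1. Introduction

### 1.1 The problem and previous results

The standard model of a wave beam in a random medium is

$$du=\tfrac i2\Delta u\,dt+i\,u\circ dB(t,x),\qquad x\in\mathbb R^d. \tag{1}$$

Here $t$ is the propagation distance and $B$ is a Gaussian field that is Brownian in $t$. The *Gaussian conjecture* says that $u(T,\cdot)$ is approximately a circular complex Gaussian field for large $T$. In particular, it predicts $\mathbb E|u|^{2n}/(\mathbb E|u|^2)^n\to n!$. Formal derivations date from the 1970s [5, 12]. The main rigorous results are the following.

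- Fouque, Papanicolaou and Samuelides [7] solved the stationary moment equations under a decorrelation hypothesis. They did not prove convergence to this stationary state.
- In weak-coupling limits, Garnier and Sølna [8] verified the Gaussian rule for fourth moments. Bal, Komorowski and Ryzhik [1] and Gu and Komorowski [10] proved Gaussianity of the phase-compensated Fourier transform.
- The strongest result is due to Bal and Nair [2], with extensions in [3]. They prove Gaussianity in physical space as a coupling parameter $\varepsilon$ tends to 0. They require an integrable covariance and a beam of width at least $\varepsilon^{-1}$. The mean number of scattering events is $O((\log\log\varepsilon^{-1})^2)$.

These results do not cover $T\to\infty$ in a fixed medium. Bal and Nair write that a direct analysis of the large-distance behavior "seems out of range" [2, §1]. Gu and Komorowski call the corresponding question for $\hat u$ "a challenging problem" [10, §3]. We solve the fixed-medium problem. To my knowledge, even the fourth-moment statement is new, for smooth media as well as for Kolmogorov turbulence.

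### 1.2 Results

Let $\Phi\ge0$ be an even function on $\mathbb R^d$, $d\ge 1$, and put $D(x)=\int(1-\cos p\cdot x)\Phi(p)\,dp$. We assume:

**(H1)** $\Phi(p)\le C(1+|p|^{-d-2+\delta})$ for some $\delta\in(0,1]$, and $\int_{|p|>1}\Phi<\infty$.

**(H2)** $c|x|^\alpha\le D(x)\le C|x|^\alpha$ for $|x|\le1$, for some $\alpha\in(0,2]$.

Given (H1), condition (H2) holds with $\alpha=2$ if $0<\int|p|^2\Phi<\infty$. It holds with $\alpha<2$ if $\Phi\asymp|p|^{-d-\alpha}$ at infinity. The Kolmogorov spectrum $\Phi=g|p|^{-11/3}$ in $d=2$ has $\alpha=5/3$ and $\delta=1/3$.

Let $\hat B(dt,dp)$ be the Hermitian-symmetric Gaussian noise with $\mathbb E|\int F\,d\hat B|^2=\int|F|^2\Phi\,dp\,dt$. Fix $\rho\ge0$ such that $0<\int_{|p|\ge\rho}\Phi<\infty$, and set

$$B(t,x)=\int_0^t\!\!\int b_p(x)\,\hat B(ds,dp),\qquad b_p(x)=e^{ip\cdot x}-\mathbf 1_{|p|<\rho}.$$

For integrable $\Phi$, the choice $\rho=0$ gives the usual stationary field. Changing $\rho$ multiplies $u$ by a phase independent of $x$.

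We define the solution of (1) as the limit of the solutions with noise restricted to $\kappa\le|p|\le\Lambda$, as $\kappa\to0$ and $\Lambda\to\infty$. Existence of the limit is proved in §2.4 and §5.3. For $L^2$ data we write $u(t)=U_tu_0$.

The relevant scales are

$$k=T^{1/\alpha},\qquad \ell=Tk,\qquad N=N_T=(k\ell)^d=T^{d(1+2/\alpha)}.$$

They are the inverse speckle size, the beam width and the number of speckles. For random variables $g_1,\dots,g_{n+m}$, define the *Wick defect*

$$\mathcal W_{n,m}(g)=\mathbb E\Big[\prod_{j=1}^n g_j\prod_{l=1}^m\bar g_{n+l}\Big]-\delta_{nm}\sum_{\pi\in S_n}\prod_{j=1}^n\mathbb E\big[g_j\bar g_{n+\pi(j)}\big].$$

It vanishes for centered circular Gaussian vectors.

**Theorem 1.** Assume (H1) and (H2), and let $n+m\ge1$. There are $c,C>0$ such that, for all $T\ge1$ and all unit vectors $\varphi_j,\psi_j\in L^2(\mathbb R^d)$, the variables $g_j=N^{1/2}\langle\varphi_j,U_T\psi_j\rangle$ satisfy

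$$|\mathcal W_{n,m}(g)|\le CT^{-c}.$$

**Theorem 2.** Assume (H1) and (H2). Consider any one of the following cases.

- **(a)** $u_0\in C_b^\infty$, $w(z)=u(T,z)$, and $a_T^2=\sup_z\mathbb E|w(z)|^2+\ell^{-d}\big(1+\sup_z\int_{|x-z|\le\ell}|u_0|^2\big)$.
- **(b)** $u_0=\delta_0$, $w(z)=u(T,z)$, and $a_T^2=T^{-d}$.
- **(c)** $u_0$ is Schwartz, $w(z)=\hat u(T,z)=\int e^{-iz\cdot x}u(T,x)\,dx$, and $a_T^2=k^{-d}$.

For $n+m\ge1$ there are $c,C>0$ such that, for all $T\geq 1$ and all points $z_j$,

$$\big|\mathcal W_{n,m}\big(w(z_1),\dots,w(z_{n+m})\big)\big|\le CT^{-c}a_T^{n+m}.$$

**Corollary 3.**

(i) Let $u_0=1$ or $u_0=\delta_0$, with $x$ arbitrary. Alternatively, let $u_0\ne0$ be Schwartz and $|x|\le c_*\ell$, for a small constant $c_*>0$. Then $u(T,x)/(\mathbb E|u(T,x)|^2)^{1/2}$ converges in law to a standard circular Gaussian, and uniformly in $x$,

$$\frac{\mathbb E|u(T,x)|^{2n}}{(\mathbb E|u(T,x)|^2)^n}=n!+O(T^{-c_n}),\qquad c_n>0.$$

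(ii) Suppose also that $r^{-\alpha}D(rx)\to D_\infty(x)$ as $r\to0$. Then the following converge, in finite-dimensional distributions, to centered circular Gaussians.

- For $u_0=1$: the field $y\mapsto u(T,y/k)$, with limiting covariance $e^{-D_\infty(y-y')}$.
- For Schwartz $u_0$ and fixed $X$: the field $y\mapsto\ell^{d/2}u(T,\ell X+y/k)$, with limiting covariance
$$(2\pi)^{-d}\|u_0\|^2\int \exp\Big(-i\eta\cdot X-\int_0^1D_\infty(y-y'+s\eta)\,ds\Big)d\eta .$$
- For Schwartz $u_0$ and fixed $\xi$: the variable $k^{d/2}\hat u(T,k\xi)$, with limiting variance $\|u_0\|^2\int e^{-iq\cdot\xi-D_\infty(q)}dq$.

For $\alpha=2$, the last item gives the limit law at fixed rescaled time in the question of [10]. For the Kolmogorov spectrum, scaling shows that the law of the plane-wave intensity at a point depends only on $gT^{11/6}$, a multiple of the Rytov variance. So (i) proves saturation of scintillation in the classical strong-fluctuation limit. The exponents we obtain are not optimized.

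### 1.3 Method

We build on Gomez's treatment of radiative transport with long-range correlations [9]. There, a non-integrable spectrum is harmless because it acts only through differences. The transport equation is that of a Lévy process, and its solution operator contains an explicit Fourier multiplier that smooths in both position and momentum [9, Theorem 3.1 and Proposition 4.1]. We apply this structure to all moments, in three steps.

1. The moment semigroup is close in operator norm to a sum, over pairings, of products of transport semigroups (§3).
2. The resulting error $T^{-c}$ is much larger than the moments themselves, which have size $N^{-n}$. Gomez's smoothing multiplier improves it to $T^{-c}N^{-n}$ (§4). Taking powers to improve an operator-norm bound is a familiar device for unitary designs [4].
3. The Lévy representation lets us pass from matrix elements to point values (§5).

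Constants $c,C>0$ may change from line to line. They may depend on $d,\Phi,\rho,u_0$ and on fixed orders and exponents, but never on times or cutoffs. We write $\|\cdot\|$ for Hilbert and operator norms, and $\|\cdot\|_r$ for the norm of $L^r(\Omega)$. Inner products are antilinear in the first slot.

## 2. Preliminaries

### 2.1 Cutoff media

Call $\Phi'=\Phi\mathbf 1_{\kappa\le|p|\le\Lambda}$, with $\kappa>0$ and $\Lambda<\infty$, a *cutoff medium*. Let $D'$ be the corresponding version of $D$.

Fix $\kappa_0\in(0,1)$ and $\Lambda_0>\max(1,\rho)$ such that

$$\Phi_0:=\Phi\mathbf 1_{\max(\kappa_0,\rho)\le|p|\le\Lambda_0}\not\equiv0,\qquad |x|^2\int_{|p|<\kappa_0}|p|^2\Phi\le D(x)\quad\text{for }|x|\le1.$$

A cutoff medium is *admissible* if $\kappa\le\kappa_0$ and $\Lambda\ge\Lambda_0$. It is *$T$-admissible* if in addition $\Lambda\ge k$.

The function $D_0$ associated with $\Phi_0$ has a positive definite Hessian at 0, is positive elsewhere, and tends to $\int\Phi_0$ at infinity. Hence $D_0(x)\ge c\min(|x|,1)^2$.

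Averaging (H2) over the ball $|x|\le1/\Lambda$ gives

$$\int\min(1,|p|^2/\Lambda^2)\,\Phi(p)\,dp\le C\Lambda^{-\alpha},\qquad\Lambda\ge1. \tag{2}$$

### 2.2 Standard formulas

Let $P=-i\nabla$, $S_t=e^{it\Delta/2}$ and $W(p,q)=e^{i(p\cdot x+q\cdot P)}$. Then

$$W(p,q)\psi(x)=e^{ip\cdot(x+q/2)}\psi(x+q),\qquad S_t^*W(p,q)S_t=W(p,q+tp),$$

$$W(p,q)W(p',q')=e^{i(q\cdot p'-p\cdot q')}W(p',q')W(p,q).$$

In a cutoff medium, (1) has a unique mild solution for $L^2$ data, and the $L^2$ norm is conserved [6]. Iterating the Itô form gives the Wiener chaos series

$$U_t=e^{-i\beta(t)-\lambda t/2}\sum_{j\ge0}i^j\int_{0<s_1<\dots<s_j<t}W(\zeta_j)\cdots W(\zeta_1)S_t\prod_{h=1}^j\hat B(ds_h,dp_h). \tag{3}$$

Here $\lambda=\int\Phi'$, $\zeta_h=(p_h,-(t-s_h)p_h)$, and $\beta$ is the real Brownian motion coming from the term $\mathbf 1_{|p|<\rho}$. The series gives $\mathbb E\|U_t^*\varphi\|^2=\|\varphi\|^2$, so the isometry $U_t$ is almost surely unitary.

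Consider $L^2(\mathbb R^{nd}\times\mathbb R^{md})$, with variables $x_j,y_l$. Itô's formula gives the usual moment equation

$$M_t:=\mathbb E\big[U_t^{\otimes n}\otimes\bar U_t^{\otimes m}\big]=e^{t(iH-V)},$$

where

$$H=\tfrac12\sum_j\Delta_{x_j}-\tfrac12\sum_l\Delta_{y_l},\qquad V=\tfrac12\int\Big|\sum_jb_p(x_j)-\sum_lb_p(y_l)\Big|^2\Phi'(p)\,dp.$$

Put $J_p=\sum_je^{ip\cdot x_j}-\sum_le^{ip\cdot y_l}$. If $n=m$, then $V=\frac12\int|J_p|^2\Phi'$. For all $n,m$, an admissible medium satisfies

$$V\ge V_0:=\tfrac12\int|J_p|^2\Phi_0(p)\,dp.$$

### 2.3 The transport semigroup

Write $K_t$ for $M_t$ when $n=m=1$. Define

$$\tilde f(\eta,q)=\int e^{i\eta\cdot X}f(X+q/2,X-q/2)\,dX.$$

This map is unitary onto $L^2((2\pi)^{-d}d\eta\,dq)$. For $f=\psi\otimes\bar\psi'$ we have $\tilde f=\langle\psi',W(\eta,q)\psi\rangle$, so $|\tilde f|\le\|\psi\|\|\psi'\|$.

In these variables the generator of $K_t$ is $\eta\cdot\nabla_q-D'(q)$. As in [9], this gives

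$$\widetilde{K_tf}(\eta,q)=e^{-G_t(\eta,q)}\tilde f(\eta,q+t\eta),\qquad G_t(\eta,q)=\int_0^tD'(q+s\eta)\,ds. \tag{4}$$

Formula (4) and its adjoint say that

$$\mathbb E\,U_t^*W(\eta,q)U_t=e^{-G_t(\eta,q)}W(\eta,q+t\eta),\qquad \mathbb E\,U_tW(\eta,q+t\eta)U_t^*=e^{-G_t(\eta,q)}W(\eta,q). \tag{5}$$

We use (5) together with the following identity. If $X$ is a random unitary, $W$ is unitary and $\mathbb EX=e^{-G}W$, then

$$\mathbb E\|(X-W)f\|^2=2(1-e^{-G})\|f\|^2\le2G\|f\|^2. \tag{6}$$

**Lemma 4.**

(a) $D'(q)\le18\,G_t(\eta,q)/t$.

(b) For admissible media, and for $\Phi_0$, we have $G_t\ge ct\min(|q|+t|\eta|,1)^2$.

(c) For $T$-admissible media and $t\le T$, we have $G_t\ge ct\min(|q|+t|\eta|,1)^\alpha-C$.

*Proof.* The function $\sqrt{D'}$ is even and subadditive. Hence $D'(q)\le8D'(q+s\eta)+2D'(q+2s\eta)$. Integrating over $0\le s\le t/2$ gives (a).

Let $R=\max(|q|,|q+t\eta|)$. Then $t|\eta|\le2R$ and $R\ge(|q|+t|\eta|)/3$. Moreover, $|q+s\eta|\ge R/2$ on a quarter of $[0,t]$. So (b) follows from $D'\ge D_0$.

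For $T$-admissible media, (2), the choice of $\kappa_0$ and $D'\ge D_0$ give $D'(x)\ge c\min(|x|,1)^\alpha-C/T$. The same argument then gives (c). ∎

**Lemma 5.** Let $Z$ and $Z'$ each be a commuting $d$-tuple of real linear combinations of positions and momenta. Suppose $[Z_a,Z'_b]=i\tau\delta_{ab}$ with $\tau\neq0$. Then, for bounded square-integrable $F,F'$,

$$\|F(Z)F'(Z')\|\le(2\pi|\tau|)^{-d/2}\|F\|_{L^2}\|F'\|_{L^2}.$$

*Proof.* By the Stone–von Neumann theorem, the operator is unitarily equivalent to $F(x)F'(\tau P)\otimes I$. The right side is the Hilbert–Schmidt norm of $F(x)F'(\tau P)$. ∎

### 2.4 Removing the cutoffs for $L^2$ data

Let $u',u''$ be the solutions with datum $\psi\in C_c^\infty$ in two nested cutoff media $\Phi'\le\Phi''$. Itô's formula gives

$$\mathbb E\|u'(t)-u''(t)\|^2=\int_0^t\operatorname{Re}\mathbb E\langle u',vu''\rangle\,ds,\qquad v(x)=\int|b_p(x)|^2(\Phi''-\Phi')\,dp.$$

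If only $\Lambda>\rho$ is increased, then $v\le\int_{|p|>\Lambda}\Phi$, uniformly in $\kappa$.

If only $\kappa$ is decreased, then $v\le o(1)(1+|x|^2)$ as $\kappa\to0$. By (3) and the Itô isometry,

$$\mathbb E\|xu'(t)\|^2=\|xS_t\psi\|^2+\tfrac{t^3}3\|\psi\|^2\int|p|^2\Phi'.$$

For fixed $\Lambda$ this is bounded uniformly in $\kappa$, and the same holds for $u''$.

Hence the cutoff solutions converge in $L^2(\Omega;L^2)$. By density and isometry, this holds for every $\psi\in L^2$.

## 3. The moment semigroup at large times

In this section the medium is admissible. For $n=m$ and $\pi\in S_n$, put

$$V_\pi=\sum_jD'(x_j-y_{\pi(j)}),\qquad K_t^\pi=e^{t(iH-V_\pi)},\qquad A_t=\sum_\pi K^\pi_t.$$

Thus $K^\pi_t$ is the tensor product of copies of $K_t$ acting on the pairs $(x_j,y_{\pi(j)})$.

**Proposition 6.** Uniformly over admissible media, $\|M_t\|\le e^{-ct}$ if $n\ne m$, and $\|M_t-A_t\|\le Ct^{-c}$ if $n=m$.

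*Proof for $n\neq m$.* It suffices to show that $\inf V_0>0$. Suppose $V_0\to0$ along a sequence of configurations. Pass to a subsequence along which each difference of two points either converges or tends to infinity. This divides the points into clusters.

By the Riemann–Lebesgue lemma, the limit of $V_0$ is a sum over clusters of terms $\frac12\int|\sum\pm e^{ip\cdot z_h}|^2\Phi_0$, where the $z_h$ are the limiting relative positions. Each of these exponential sums must vanish on a set of positive measure, and hence identically. Taking $p=0$ shows that every cluster contains equally many $x$'s and $y$'s. This contradicts $n\ne m$. ∎

For the rest of the section, $n=m$. For an *edge* $e=(j,l)$, let

$$q_e=x_j-y_l,\qquad \eta_e=-(P_{x_j}+P_{y_l}).$$

These operators commute and are the variables of (4). Let $\Pi_e(a,b)$ be the projection onto $\{|q_e|\le a,\ |\eta_e|\le b\}$, and put $\Pi^\pi(a,b)=\prod_j\Pi_{(j,\pi(j))}(a,b)$.

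Two distinct edges are *adjacent* if they share a variable. Applying Lemma 5 to $\eta_e$ and $q_{e'}$ gives, for adjacent $e,e'$ and for $\pi\ne\sigma$,

$$\|\Pi_e(a,b)\Pi_{e'}(a,b)\|+\|\Pi^\pi(a,b)\Pi^\sigma(a,b)\|\le C(ab)^{d/2}. \tag{7}$$

### 3.1 Pairs decouple

**Lemma 7.** For $s\ge1$ and $t\ge0$,

$$\|M_tK_s^\pi-K^\pi_{t+s}\|\le Cs^{-c},\qquad\|(M_t-K_t^\pi)\Pi^\pi(1,1/s)\|\le Cs^{-c}.$$

*Proof.* Let $q_j,X_j,\eta_j$ be the variables of the $j$th pair. Expanding $|J_p|^2$ gives $V-V_\pi=\sum_{j<l}C_{jl}$, where

$$C_{jl}=\int\omega(p)e^{ip\cdot(X_j-X_l)}dp,\qquad\omega(p)=4\sin\tfrac{p\cdot q_j}2\,\sin\tfrac{p\cdot q_l}2\;\Phi'(p).$$

The sine factors cancel the singularity of $\Phi$. Indeed $\int|\omega|\le D'(q_j)+D'(q_l)$, and so $|V-V_\pi|\le nV_\pi$.

Let $f$ lie in the range of $\Pi^\pi(a,b)$, and fix the variables $q$. By (H1), $|\omega(p)|\le C(1+a^2|p|^{\delta-d})$. Tile $p$-space by cubes $Q$ of side $b$. Then

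$$\sup_Q\int_Q|\omega|\le C(b^d+a^2b^\delta).$$

The part of $C_{jl}f$ coming from $p\in Q$ has its $\eta_j$-support within distance $b$ of $-Q$. These sets have bounded overlap. At fixed $q$, the squared norm of $C_{jl}f$ is therefore at most $C\sum_Q(\int_Q|\omega|)^2$ times that of $f$. Integrating in $q$ yields

$$\|(V-V_\pi)f\|^2\le C(b^d+a^2b^\delta)\langle f,V_\pi f\rangle. \tag{8}$$

For $r\ge1$, take $a=r^{-1/2+\delta/8}$ and $b=a/r$. Then $b^d+a^2b^\delta\le2r^{-1-\delta/4}$.

By (4), $K_r^\pi$ is a unitary shear followed by multiplication by $e^{-\mathbf G}$, where $\mathbf G=\sum_jG_r(\eta_j,q_j)$. Lemma 4 gives $V_\pi\le18\mathbf G/r$ everywhere, and $\mathbf G\ge cr^{\delta/4}$ off the support of $\Pi^\pi(a,b)$. Hence

$$\|V_\pi^{1/2}K_r^\pi\|\le Cr^{-1/2},\qquad\|V_\pi(1-\Pi^\pi(a,b))K_r^\pi\|\le Ce^{-cr^{\delta/4}}.$$

Combining these bounds with (8) and $|V-V_\pi|\le nV_\pi$, we obtain

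$$\|(V-V_\pi)K_r^\pi\|\le Cr^{-1-\delta/8}. \tag{9}$$

As in Cook's method in scattering theory, we now integrate Duhamel's formula

$$M_t-K_t^\pi=-\int_0^tM_{t-r}(V-V_\pi)K^\pi_r\,dr.$$

Multiplying on the right by $K_s^\pi$ and using (9) proves the first claim.

For $r\le s$, the range of $K_r^\pi\Pi^\pi(1,1/s)$ lies in that of $\Pi^\pi(2,1/s)$, where $V_\pi\le C$. So (8) gives $\|(V-V_\pi)K_r^\pi\Pi^\pi(1,1/s)\|\le Cs^{-\delta/2}$. Use this bound for $r\le s^{\delta/4}$ and (9) for larger $r$. This proves the second claim. ∎

### 3.2 Slowly decaying states are paired

**Lemma 8.** Let $\mu=3+8/\delta$, $s\ge1$ and $\|f\|\le1$. If $\epsilon:=\|f\|^2-\|M_sf\|^2\le s^{-\mu}$, then

$$\Big\|f-\sum_\pi\Pi^\pi(1,1/s)f\Big\|\le Cs^{-1/16}.$$

*Proof.* Let $\mathcal V=s^{-1}\int_0^se^{-irH}V_0e^{irH}dr$ be the average of $V_0$ along the free flow.

**Step 1: $\langle f,\mathcal Vf\rangle\le C/s$.** The energy identity reads

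$$2\int_0^s\langle M_rf,VM_rf\rangle\,dr=\epsilon. \tag{10}$$

Split $\Phi'$ into the parts $|p|<h$ and $|p|\ge h$, with $h=s^{-4/\delta}$. Label the corresponding objects by $<$ and $>$. By (H1), $\|V_>\|\le Ch^{-2}$ and $D_<(x)\le Ch^\delta|x|^2$.

For $r\le s$, Duhamel's formula, the inequality $0\le V_>\le V$ and (10) give

$$\|M_r^<f-M_rf\|\le\int_0^s\|V_>M_{r'}f\|\,dr'\le Ch^{-1}(s\epsilon)^{1/2}\le C/s.$$

Let $\mathcal U_r=(U_r^<)^{\otimes n}\otimes(\bar U_r^<)^{\otimes n}$. It is unitary with mean $M_r^<$. Therefore

$$\mathbb E\|\mathcal U_rf-M_rf\|^2=\|f\|^2-\|M_rf\|^2-2\operatorname{Re}\langle M_r^<f-M_rf,M_rf\rangle\le C/s.$$

Apply (5) and (6) to each of the $2n$ terms of $J_p$. For $|p|\le\Lambda_0$ this gives

$$\mathbb E\big\|(\mathcal U_r^*J_p\,\mathcal U_r-e^{-irH}J_pe^{irH})f\big\|^2\le C\int_0^sD_<(r'p)\,dr'\le Cs^3h^\delta=C/s.$$

Since $|J_p|\le2n$, the last two displays imply

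$$\|J_pe^{irH}f\|^2\le C\|J_pM_rf\|^2+C/s.$$

Integrate against $\Phi_0(p)\,dp\,dr/s$, and use (10) and $V_0\le V$. This proves Step 1.

**Step 2: the structure of $\mathcal V$.** Let $\lambda_0=\int\Phi_0$ and $R_0=1-D_0/\lambda_0$. Then $R_0\in L^2\cap L^\infty$, and

$$V_0/\lambda_0=n-\sum_eR_0(q_e)+\sum_{j<l}\big[R_0(x_j-x_l)+R_0(y_j-y_l)\big].$$

The free flow replaces $x_j$ by $x_j+rP_{x_j}$ and $y_l$ by $y_l-rP_{y_l}$. Let $Q_e$ be the time average of $R_0(q_e)$. Let $F$ be the time average of any one term $R_0(x_j-x_l)$ or $R_0(y_j-y_l)$.

Write $F^2$, and $Q_eQ_{e'}$ for adjacent edges, as double time averages. Lemma 5 applies to the integrands, with $|\tau|=2|r-r'|$ and $|\tau|=|r-r'|$ respectively. As $F$ is self-adjoint,

$$\|F\|^2+\|Q_eQ_{e'}\|\le\frac C{s^2}\int_0^s\!\!\int_0^s\min(1,|r-r'|^{-d/2})\,dr\,dr'\le Cs^{-1/2}. \tag{11}$$

In particular,

$$\mathcal V/\lambda_0\ge n-\sum_eQ_e-Cs^{-1/4}.$$

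**Step 3: extracting a pairing.** Write $\Pi_e=\Pi_e(1,1/s)$. The operator $Q_e$ is the function $s^{-1}\int_0^sR_0(q_e-r\eta_e)\,dr$ of the commuting variables $q_e,\eta_e$. It is at most 1. By Lemma 4(b), it is at most $1-c_0$ off the support of $\Pi_e$, for some $c_0\in(0,1)$.

Let $E_e=\mathbf 1(Q_e>s^{-1/8})$. Then

$$Q_e\le(1-c_0)E_e+c_0\Pi_e+s^{-1/8}.$$

For adjacent edges, (11) gives $\|E_eE_{e'}\|\le s^{1/4}\|Q_eQ_{e'}\|\le Cs^{-1/4}$. The norm of $\sum_lE_{(j,l)}$ equals that of the block matrix $(E_{(j,l)}E_{(j,l')})_{l,l'}$, so it is at most $1+Cs^{-1/4}$. With $\Theta_j=\sum_l\Pi_{(j,l)}$, we conclude that

$$\mathcal V/\lambda_0\ge c_0\sum_j(1-\Theta_j)-Cs^{-1/8}.$$

By (7), $(1-\Theta_j)^2=1-\Theta_j+O(s^{-1/2})$ in norm. Step 1 now gives $\|(1-\Theta_j)f\|\le Cs^{-1/16}$ for every $j$. Telescoping, we get

$$\|f-\Theta_1\cdots\Theta_nf\|\le Cs^{-1/16}.$$

Expand the product into terms $\Pi_{(1,l_1)}\cdots\Pi_{(n,l_n)}$. If the $l_j$ are distinct, the term is $\Pi^\pi(1,1/s)$ with $\pi(j)=l_j$.

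Otherwise, choose $j<j'$ with $l_j=l_{j'}$ and with no occurrence of this value in between. The $j$th factor commutes with the intervening factors, so the term is $O(s^{-1/2})$ by (7). This proves the lemma. ∎

### 3.3 Proof of Proposition 6 for $n=m$

We may assume that $t$ is large. The operators $M_t$, $K_t^\pi$ and $\Pi^\pi$ are invariant under transposition $X\mapsto\overline{X^*}$.

By Lemma 4(b), $K_t^\pi=\Pi^\pi(1,1/t)K_t^\pi+O(e^{-ct})$. Together with its transpose and (7), this gives $\|K_t^\sigma K_t^\pi\|\le Ct^{-1/2}$ for $\sigma\ne\pi$. The first bound of Lemma 7 and its transpose then yield

$$\|(M_t-A_t)K_t^\pi\|\le Ct^{-c},\qquad\|A_tM_{2t}-A_{3t}\|\le Ct^{-c}. \tag{12}$$

Let $\|f\|=1$ and $s=t^{1/(\mu+2)}$. The interval $[0,t]$ contains at least $s^\mu$ disjoint intervals of length $s$, and $\|M_rf\|^2$ is nonincreasing. So for some $r\le t$, the vector $g=M_rf$ satisfies the hypothesis of Lemma 8. That lemma and the second bound of Lemma 7 give

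$$M_{2t}f=M_{2t-r}\,g=\sum_\pi K_t^\pi\big[K^\pi_{t-r}\Pi^\pi(1,1/s)g\big]+O(t^{-c}).$$

The vectors in brackets have norm at most 1. By the first bound in (12), $\|(M_t-A_t)M_{2t}\|\le Ct^{-c}$. The second bound in (12) now gives $\|M_{3t}-A_{3t}\|\le Ct^{-c}$. ∎

## 4. Proof of Theorem 1

We prove the theorem uniformly over $T$-admissible media. Matrix elements are bounded by 1, so §2.4 then allows us to remove either or both cutoffs.

For $n\ne m$ the theorem follows at once from Proposition 6. Let $n=m$. A *product state* is a tensor product of $2n$ unit vectors.

**Lemma 9.** If $\Psi$ is a product state and $1\le t\le T$, then

$$\|M_t\Psi\|+\|M_t^*\Psi\|\le CN_t^{-n/2}.$$

*Proof.* Let $f=\psi\otimes\bar\psi'$ with unit vectors $\psi,\psi'$. Then $|\tilde f|\le1$ and $\|f\|=1$. Split (4) into the region $|q|+t|\eta|\le1$ and its complement. Lemma 4 gives

$$\|K_tf\|^2\le C\int e^{-ct(|q|+t|\eta|)^\alpha}d\eta\,dq+e^{-ct}\le C/N_t.$$

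Hence $\|A_t\Psi\|\le CN_t^{-n/2}$ for every product state. Since $M_r\Psi$ is an average of product states,

$$\|A_tM_r\Psi\|\le CN_t^{-n/2}\qquad\text{for all }r\ge0. \tag{13}$$

Let $c$ be the exponent in Proposition 6, and fix an integer $\nu$ with $c\nu\ge nd(1+2/\alpha)/2$. For $t<\nu$ the lemma is trivial. Otherwise put $\tau=t/\nu$ and $E=M_\tau-A_\tau$. Telescoping gives

$$M_t=M_\tau^\nu=E^\nu+\sum_{j=0}^{\nu-1}E^jA_\tau M_\tau^{\nu-1-j}.$$

The first term has norm at most $Ct^{-c\nu}\le CN_t^{-n/2}$. Each of the other terms, applied to $\Psi$, has norm at most $CN_t^{-n/2}$ by (13). The bound for $M_t^*$ follows by complex conjugation. ∎

Now let

$$\Psi=\bigotimes_j\psi_j\otimes\bigotimes_l\bar\psi_{n+l},\qquad \Xi=\bigotimes_j\varphi_j\otimes\bigotimes_l\bar\varphi_{n+l}.$$

The moment to be computed is $N^n\langle\Xi,M_T\Psi\rangle$.

Put $s=T^{1-a}$ and $\tau=T-2s$, with $a>0$ small. We may assume that $T$ is so large that $\tau\ge T/2$. By Proposition 6 and Lemma 9,

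$$\langle\Xi,M_T\Psi\rangle=\sum_\pi\langle M_s^*\Xi,K_\tau^\pi M_s\Psi\rangle+O(T^{-c}N_s^{-n}). \tag{14}$$

Fix $a$ so small that the error is $O(T^{-c/2}N^{-n})$.

Let $U,U'$ be independent copies of $U_s$. The $\pi$ term in (14) equals $\mathbb E\prod_jZ_{j,n+\pi(j)}$, where

$$Z_{jl}=\big\langle U'^*\varphi_j\otimes\overline{U'^*\varphi_l},\;K_\tau\big(U\psi_j\otimes\overline{U\psi_l}\big)\big\rangle.$$

The semigroup property gives $\mathbb EZ_{jl}=N^{-1}\mathbb E[g_j\bar g_l]$. It remains to show that $Z_{jl}$ is close to its mean. By (4),

$$Z_{jl}=(2\pi)^{-d}\int\overline{\langle\varphi_l,U'W(\eta,q)U'^*\varphi_j\rangle}\;e^{-G_\tau(\eta,q)}\,\langle\psi_l,U^*W(\eta,q+\tau\eta)U\psi_j\rangle\,d\eta\,dq.$$

Put $\mathfrak r=|q|+T|\eta|$. Both matrix elements have norm 1 in $L^2((2\pi)^{-d}d\eta\,dq)$. So the region $\mathfrak r>1$ contributes at most $e^{-cT}$.

On $\mathfrak r\le1$, both matrix elements are bounded by 1, and $e^{-G_\tau}\le Ce^{-cT\mathfrak r^\alpha}$. In this region we also have $D'(q+r\eta)\le C\mathfrak r^\alpha$ for $|r|\le T$. By (5) and (6), each matrix element is therefore within $C(s\mathfrak r^\alpha)^{1/2}$ of a deterministic number in $L^2(\Omega)$. Integrating, we obtain

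$$|Z_{jl}|\le C/N\quad\text{almost surely},\qquad\|Z_{jl}-\mathbb EZ_{jl}\|_2\le C(s/T)^{1/2}/N.$$

Hence

$$\mathbb E\prod_jZ_{j,n+\pi(j)}=\prod_j\mathbb EZ_{j,n+\pi(j)}+O(T^{-a/2}N^{-n}).$$

Inserting this in (14) proves Theorem 1. ∎

## 5. Proof of Theorem 2

Let $\varphi_z=\delta_z$ in cases (a) and (b), and $\varphi_z=e^{iz\cdot x}$ in case (c). The free amplitude

$$F_z(\zeta)=\langle\varphi_z,W(\zeta)S_Tu_0\rangle$$

is a bounded function of $\zeta\in\mathbb R^{2d}$. In a cutoff medium, $w(z)=w^{\kappa,\Lambda}(z)$ is given by the series (3). Its $j$th kernel is $F_z(\zeta_1+\dots+\zeta_j)$ times a phase that depends only on the $\zeta_h$.

Let $Y$ be the compound Poisson process with Lévy measure $\Phi'dp$, and put $\mathcal Z=(Y_T,-\int_0^TY_s\,ds)$. The Itô isometry gives a version of the Lévy representation of [9]:

$$\mathbb E\big[w(z)\overline{w(z')}\big]=\mathbb E\big[F_z(\mathcal Z)\overline{F_{z'}(\mathcal Z)}\big]. \tag{15}$$

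The same identity holds for the series built from any bounded amplitudes.

In §5.1 and §5.2, $T\ge1$ and the media are $T$-admissible.

### 5.1 Localization

Fix an even $\chi\in C_c^\infty(\{|x|<2\})$ with $0\le\chi\le1$ and $\chi=1$ on the unit ball. For $R\ge\Lambda$, define $w_R(z)=\langle\varphi,U_T\psi\rangle$ using the following $L^2$ functions.

| Case | $\varphi$ | $\psi$ |
|---|---|---|
| (a) | $\chi(P/R)\delta_z$ | $\chi((x-z)/(TR))\,u_0$ |
| (b) | $\chi((P-z/T)/R)\delta_z$ | $\chi((P-z/T)/R)\delta_0$ |
| (c) | $\chi(x/(TR))\,e^{iz\cdot x}$ | $u_0$ |

In each case, $|w_R(z)|\le\|\varphi\|\|\psi\|\le C(TR)^d$.

**Lemma 10.** For all $r\ge2$ and $\gamma>0$,

$$\sup_z\|w(z)-w_R(z)\|_r\le C_{r,\gamma}(T\Lambda)^d(\Lambda/R)^\gamma.$$

*Proof.* Let $F_{z,R}$ be the free amplitude of $w_R(z)$, and put $\mathcal E=|F_z-F_{z,R}|$. We claim that

$$\mathcal E\le CT^{d/2}\ \text{ everywhere},\qquad\mathcal E(p,q)\le C_\gamma T^{d/2}R^{-\gamma}\ \text{ if }|p|\le \tfrac R4,\ |q|\le \tfrac{TR}4. \tag{16}$$

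The function $|S_Tv(x)|$ equals $(2\pi T)^{-d/2}$ times the modulus of the Fourier transform of $e^{i|y|^2/2T}v(y)$ at $x/T$. So for Schwartz $v$,

$$|S_Tv(x)|\le CT^{-d/2}(1+|x|/T)^{-\gamma}. \tag{17}$$

Summing over a partition of unity at unit scale gives, for $v\in C_b^\infty$,

$$|S_Tv(x)|\le CT^{d/2}\big(1+\operatorname{dist}(x,\operatorname{supp}v)/T\big)^{-\gamma}. \tag{18}$$

The constant in (18) is bounded by a multiple of some $C^j$ norm of $v$.

*Case (a).* Here $\mathcal E=|S_T[u_0-\chi((P+p)/R)\psi](z+q)|$. The bracket is uniformly bounded in every $C^j$, which gives the first bound in (16). For the second, write the bracket as

$$(u_0-\psi)+\big(1-\chi((P+p)/R)\big)\psi.$$

The first summand vanishes within distance $TR$ of $z$. For $|p|\le R/4$, the second is $O(R^{-\gamma})$ in every $C^j$. This follows from Taylor's formula, since the convolution kernel of $\chi((P+p)/R)$ has integral 1 and vanishing higher moments. Now apply (18).

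*Case (b).* The first bound holds because $|S_T\delta_0|=(2\pi T)^{-d/2}$ and the multipliers have kernels bounded in $L^1$. Substituting $z/T+R\xi$ for the frequency gives the oscillatory integral

$$\mathcal E=\Big(\frac R{2\pi}\Big)^d\Big|\int e^{iRq\cdot\xi-iTR^2|\xi|^2/2}\big[1-\chi(\xi+p/R)\chi(\xi)\big]d\xi\Big|.$$

For $p,q$ as in (16), the amplitude vanishes on $|\xi|\le3/4$, while the stationary point lies in $|\xi|\le1/4$. Repeated integration by parts gives the second bound.

*Case (c).* Here $\mathcal E\le\int_{|x|\ge TR}|S_Tu_0(x+q)|\,dx$, and (17) gives both bounds. This proves (16).

Next, by symmetry, (2) and $\Lambda\ge k$, any deterministic $\theta(s)$ with $|\theta|\le1/\Lambda$ satisfies

$$\mathbb E\exp\int_0^T\theta\cdot dY=\exp\int_0^T\!\!\int(\cosh(\theta\cdot p)-1)\Phi'\,dp\,ds\le C.$$

So $\mathcal Z$ lies outside the region in (16) with probability at most $Ce^{-cR/\Lambda}$. By (15), applied to $F_z-F_{z,R}$,

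$$\|w-w_R\|_2\le C_\gamma T^{d/2}(\Lambda/R)^\gamma.$$

Interpolating with the deterministic bound on $w_R$ gives $\|w_{2R}-w_R\|_r\le C(TR)^d(\Lambda/R)^{2\gamma/r}$. Since $\gamma$ is arbitrary, summing over $R,2R,4R,\dots$ proves the lemma. ∎

### 5.2 Large jumps

**Lemma 11.** For $\Lambda'>\Lambda$ and $r\ge2$,

$$\|w^{\kappa,\Lambda'}(z)-w^{\kappa,\Lambda}(z)\|_r\le C_r(k/\Lambda)^{\alpha/2}\sup_y\|w^{\kappa,\Lambda}(y)\|_r,$$

$$\|w^{\kappa,\Lambda}(z)\|_2\le C\|w^{\kappa,\Lambda'}(z)\|_2.$$

*Proof.* We may drop the common phase $e^{-i\beta(T)}$. Split the noise into a low part, $|p|\le\Lambda$, and an independent high part, $\Lambda<|p|\le\Lambda'$. By (2),

$$\vartheta:=T\int_{\Lambda<|p|\le\Lambda'}\Phi\le C(k/\Lambda)^\alpha\le C.$$

Group the orthogonal series (3) by the number of high factors:

$$w^{\kappa,\Lambda'}(z)=e^{-\vartheta/2}\sum_{j\ge0}I_j,\qquad I_j=i^j\int_{s_1<\dots<s_j}v_j\prod_{h=1}^j\hat B_{\rm high}(ds_h,dp_h).$$

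Here $I_0=w^{\kappa,\Lambda}(z)$, and the kernels $v_j$ depend only on the low noise.

Fix the high variables $(s_h,p_h)$, and commute all high Weyl operators to the left of the low ones. A low factor with variables $(s,p)$ acquires the phase $e^{ip\cdot\sigma(s)}$, where

$$\sigma(s)=\sum_h(s-s_h)_+\,p_h.$$

The noise $e^{ip\cdot\sigma(s)}\hat B_{\rm low}(ds,dp)$ has the same law as $\hat B_{\rm low}$. Moreover, a Weyl operator maps $\varphi_z$ to a phase times some $\varphi_y$. Therefore $|v_j|$ has the same law as $|w^{\kappa,\Lambda}(y)|$, for a deterministic point $y$.

We use Gaussian hypercontractivity: $\|I\|_r\le(r-1)^{j/2}\|I\|_2$ for $I$ in the $j$th Wiener chaos [11, Chapter 5]. Apply it conditionally on the low noise, and then apply Minkowski's inequality in $L^{r/2}$. This gives

$$\|I_j\|_r\le(r-1)^{j/2}\big(\vartheta^j/j!\big)^{1/2}\sup_y\|w^{\kappa,\Lambda}(y)\|_r.$$

Summing over $j\geq1$, and using $1-e^{-\vartheta/2}\le\vartheta^{1/2}$, proves the first claim. The second follows from the orthogonality of the $I_j$. ∎

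### 5.3 Existence of point values

Fix $T\ge1$ and $\Lambda\ge\max(k,\Lambda_0)$. By §2.4, each bounded variable $w_R(z)$ converges in every $L^r(\Omega)$ as $\kappa\to0$. Lemma 10 is uniform in $\kappa$. Hence $w^{\kappa,\Lambda}(z)$ converges in $L^r$ to a limit $w^\Lambda(z)$, and it is bounded in $L^r$ uniformly in $\kappa$ and $z$.

Lemma 11 extends this bound uniformly to all $\Lambda'>\Lambda$. A second application shows that the family is Cauchy as $\Lambda'\to\infty$, uniformly in $\kappa$.

Thus $w(z)=\lim w^{\kappa,\Lambda}(z)$ exists in every $L^r(\Omega)$, $r<\infty$. From now on $w$ denotes this limit.

### 5.4 Conclusion

We first record the second moments, obtained from (4) and (15) by removing the cutoffs:

$$u_0=1:\quad\mathbb E\,u(T,x)\overline{u(T,y)}=e^{-TD(x-y)};\qquad u_0=\delta_0:\quad\mathbb E|u(T,x)|^2=(2\pi T)^{-d}. \tag{19}$$

For Schwartz $u_0$, let $f=u_0\otimes\bar u_0$. Then $\tilde f$ is Schwartz, $\tilde f(0,0)=\|u_0\|^2$, and

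$$k^d\,\mathbb E|\hat u(T,k\xi)|^2=\int e^{-iq\cdot\xi-TD(q/k)}\tilde f(0,q/k)\,dq. \tag{20}$$

By (H2) and $D\ge D_0$, the integral in (20) is bounded uniformly in $T$ and $\xi$.

In all three cases we therefore have

$$\sup_z\|w(z)\|_2\le Ca_T,\qquad a_T\ge\ell^{-d/2}.$$

The functions in the table of §5.1 satisfy

$$\|\varphi\|\|\psi\|\le C(R/k)^dN^{1/2}a_T. \tag{21}$$

In case (a), this follows by covering a ball of radius $2TR$ with $C(R/k)^d$ balls of radius $\ell$. In cases (b) and (c), the left side is a constant times $R^d$ and $(TR)^{d/2}$ respectively.

Fix an even $r\ge\max(2,n+m)$. Take $\Lambda=kT^b$ and $R=kT^{2b}$, with $b>0$ small and $T$ large. Let $w_R$ be computed in the medium with $\kappa=0$ and upper cutoff $\Lambda$.

Theorem 1 holds uniformly for these media, as shown in §4. By (21), if $b$ is small enough, then

$$|\mathcal W_{n',m'}(w_R)|\le CT^{-c+2bd(n'+m')}a_T^{n'+m'}\le CT^{-c/2}a_T^{n'+m'} \tag{22}$$

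for both $(n',m')=(n,m)$ and $(n',m')=(r/2,r/2)$, at arbitrary points.

Lemma 10, with $\gamma$ large, gives $\|w^\Lambda-w_R\|_r\le Ca_T/T$. Lemma 11 gives $\|w^\Lambda\|_2\le Ca_T$, and so $\|w_R\|_2\le Ca_T$. By (22) with $n'=m'=r/2$, it follows that $\|w_R\|_r\le Ca_T$. Hence $\|w^\Lambda\|_r\le Ca_T$, uniformly in $z$.

The first bound of Lemma 11 now yields

$$\sup_z\|w(z)-w_R(z)\|_r\le C\big(T^{-\alpha b/2}+T^{-1}\big)a_T.$$

By Hölder's inequality we may replace $w_R$ by $w$ in (22), at the cost of a smaller exponent. For bounded $T$, the claim follows from the moment bounds of §5.3. This proves Theorem 2. ∎

## 6. Proof of Corollary 3

Gaussian laws are determined by their moments. By Theorem 2, it therefore suffices to determine the size of $a_T$ and the second moments.

For $u_0=1$ and $u_0=\delta_0$, formula (19) gives $a_T^2\asymp\mathbb E|u(T,x)|^2$. Under the hypothesis of (ii), $TD(y/k)\to D_\infty(y)$. This proves all the claims for these two sources.

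For Schwartz $u_0$, formula (4) gives

$$\ell^d\,\mathbb E\Big[u\big(T,\ell X+\tfrac q{2k}\big)\overline{u\big(T,\ell X-\tfrac q{2k}\big)}\Big]=\int e^{-i\eta\cdot X-T\int_0^1D((q+s\eta)/k)ds}\,\tilde f\Big(\frac\eta\ell,\frac{q+\eta}k\Big)\frac{d\eta}{(2\pi)^d}.$$

The region $|q|+|\eta|>k$ contributes $O(k^de^{-cT})$. In the remaining region, the damping exponent is comparable to $(|q|+|\eta|)^\alpha$, by (H2) and the proof of Lemma 4.

Take $q=0$. Then $\sup_x\mathbb E|u(T,x)|^2\le C\ell^{-d}$, so $a_T^2\asymp\ell^{-d}$. By dominated convergence, we may replace $\tilde f$ by $\|u_0\|^2$ on $|\eta|\le k$, with an error $o(1)$ that is uniform in $X$. Since $\cos(\eta\cdot X)\ge1-|\eta||X|$, it follows that

$$\mathbb E|u(T,x)|^2\ge c\,\ell^{-d}\qquad\text{for }|x|\le c_*\ell\text{ and large }T.$$

This proves (i). Dominated convergence in the covariance formula above and in (20) gives the limits stated in (ii). ∎
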